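\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{times}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lo}{\underline{u}}
\newcommand{\up}{\overline{u}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\Sy}{\mathscr{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\smallskip\noindent{\sl Proof:}\ }
\newcommand{\fin}{\hfill$\square$\par\medskip}
\date{}
\begin{document}

\begin{center}
{\Large Symmetry breaking and multiple maxima for stable solutions}\\[0.1cm]
{\Large of elliptic equations in convex domains close to a ball}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
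\end{center}

\vspace*{0.5cm}
{\small\noindent
{\bf Abstract:} We consider positive solutions of $-\Delta u=f(u)$ in a smooth, uniformly convex domain $\Omega\subset\R^N$, with $u=0$ on $\partial\Omega$. First we show that for $N\geq3$ a strictly stable solution can have arbitrarily many local maxima. Thus the theorem of Cabr\'e and Chanillo on the uniqueness of the critical point does not extend to any dimension $N\geq 3$.

\noindent
Then we show that for $N\geq4$ a strictly stable solution in a centrally symmetric domain need not be even. More generally, reflections are the only orthogonal involutions that always pass from the domain to the solution. In both results $f$ is a positive polynomial, and $\Omega$ may be taken arbitrarily close to a ball in the $C^\infty$ topology.}

\section*{1. Introduction}
\setcounter{section}{1}\setcounter{equation}{0}

Let $\Omega\subset\R^N$ be a bounded smooth domain and let $f$ be locally Lipschitz. Much of what is known about the shape of the solutions of
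$$
{\bf (P)}\quad\left\{
\begin{array}{l}
u\in C^2(\overline\Omega),\\
u>0,\quad -\Delta u=f(u)\ \mbox{ in }\Omega,\\
u=0\ \mbox{ on }\partial\Omega
\end{array}\right.
$$
goes back to the following result of Gidas, Ni and Nirenberg \cite{GNN}, see also \cite{BN}.

\hd{Theorem A.}{\sl Let $\Omega$ be convex and symmetric about the hyperplane $\{x_i=0\}$, and let $u$ solve {\bf (P)}. Then $u$ is even in $x_i$, and $\partial u/\partial x_i<0$ in $\Omega\cap\{x_i>0\}$.}
\medskip

In particular, $u$ is radial if $\Omega$ is a ball, and $u$ has exactly one critical point if $\Omega$ is symmetric about all $N$ coordinate hyperplanes. For degenerate operators and non-Lipschitz $f$, see \cite{DP} and \cite{Br}. In that setting non-radial solutions in a ball do exist. Brock and Tak\'a\v{c} \cite{BT} asked whether they can be physically relevant, and showed under mild conditions that they are never local minimizers of the energy.

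For {\bf (P)} the energy is
$$
J(v)=\int_\Omega\Big(\frac12|\nabla v|^2-F(v)\Big)dx,\qquad F'=f,
$$
defined on $X=\{v\in C^1(\overline\Omega):\ v=0\mbox{ on }\partial\Omega\}$. If $f\in C^1$, a solution is called {\sl stable} if the first Dirichlet eigenvalue of $-\Delta-f'(u)$ is non-negative, and {\sl strictly stable} if it is positive. A strictly stable solution is a strict local minimizer of $J$ in $X$.

It is natural to ask how much of this picture depends on the presence of mirrors. Let $\Omega$ be convex, and let $u$ be a solution of {\bf (P)}, or even a strictly stable one.
\begin{itemize}
\item[{\bf (Q1)}] Does $u$ have only one critical point?
\item[{\bf (Q2)}] Does $u$ inherit symmetries of $\Omega$ other than reflections? For instance, is $u$ even if $\Omega=-\Omega$?
\end{itemize}

Question {\bf (Q1)} has a long history, which is surveyed in \cite{Gr}. The answer is positive for the torsion function and for the first eigenfunction, whose level sets are convex \cite{ML}, \cite{BL}. Lions \cite{Li} suggested that the level sets should be convex for every $f$. This was disproved by Hamel, Nadirashvili and Sire \cite{HNS}, but their domains have enough mirrors for Theorem A to give a single critical point. The main result for general $f$ is due to Cabr\'e and Chanillo \cite{CC}. Here and below, {\sl uniformly convex} means that all principal curvatures of the boundary are positive.

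\hd{Theorem B.}{\sl Let $\Omega$ be a smooth, uniformly convex domain in $\R^2$, or a smooth, uniformly convex domain of revolution in $\R^N$. If $f\geq0$ is smooth, then every stable solution of {\bf (P)} has exactly one critical point.}
\medskip

Planar domains whose curvature may vanish are treated in \cite{DGM}. Without convexity the conclusion fails, as dumbbell domains show \cite{Da}. The results closest to ours are those of Gladiali and Grossi \cite{GG} and of De Regibus and Grossi \cite{DG}. They construct stable solutions with many maxima in nearly convex planar domains and, for $N\geq3$, in domains of positive mean curvature. Those domains are not convex.

As for {\bf (Q2)}, the answer is positive whenever the solution is unique. See \cite{CLPZZ} for a recent uniqueness theorem for $f(u)=u^q$ in convex planar domains. For a fixed $f$, solutions in domains close to a ball are known to be almost radial \cite{Ro}. To the best of our knowledge, both questions have remained open for general $f$ in convex domains of dimension $N\geq3$.

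We answer {\bf (Q1)} in the negative for all $N\geq3$, and {\bf (Q2)} in the negative for all $N\geq4$. Let $B$ be the unit ball. Our domains are the Minkowski sums
\begin{equation}\label{dom}
\Omega_\eps=B+\eps D,\qquad 0<\eps\leq1,
\end{equation}
where $D$ is a fixed smooth, uniformly convex domain. They are smooth and uniformly convex, and they converge to $B$ in $C^\infty$ as $\eps\to0$. For a suitable $D$ and every $\eps$, we find a positive polynomial $f$ and a strictly stable solution of {\bf (P)} in $\Omega_\eps$ with one of the following properties.
\begin{itemize}
\item For $N\geq3$, the solution has at least $k$ local maxima, where $k$ is prescribed. The domain is symmetric about $N-1$ coordinate hyperplanes (Theorem 4.1).
\item For $N\geq4$, the solution is not even, although $\Omega_\eps=-\Omega_\eps$. The same holds for every orthogonal involution other than the identity and the reflections (Theorem 5.2 and Corollary 5.3).
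\end{itemize}
So the stability theorem of \cite{BT} has no analogue for central symmetry, even for the Laplacian and arbitrarily close to the ball. The following example is only meant to explain the mechanism and is not used in the proofs.

\hd{Example 1.1.} In a thin convex domain $\{(y,z):\ y\in K,\ |z|<h(y)\}$ the concave thickness $h$ acts on the base $K$ as a convex potential. Such a potential can confine the high values of $u$ to any prescribed convex set $K_0\subset K$. At much lower values we let $f$ create a sharp interface. It has constant mean curvature, stays in $K$ and must enclose $K_0$. The two convex sets can be chosen independently of each other.

If $K$ is a planar wedge and $K_0$ lies near its narrow end, then the interface can have a second component at the wide end. This gives a second maximum.

Now let $K\subset\R^3$ be a round tube. Let $K_0$ be a centrally symmetric tube inside it, round in the middle and slightly triangular towards the ends. Near either end the interface can cling to $K_0$ or inflate towards $\partial K$, and an inflated part cannot pass through the middle. Inflating just one end breaks the symmetry.
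\medskip

The paper has two parts. Sections 2 and 3 develop a calculus of strict sub- and supersolutions. Its outcome, Theorem 3.3, transfers a configuration for an equation with a convex potential in $\R^n$ to problem {\bf (P)} in a domain \eqref{dom} of higher dimension. Sections 4 and 5 apply it to the two geometries of Example 1.1.

Several ingredients are classical. The interface barriers are those used for the Allen--Cahn equation in \cite{Ch}, \cite{ESS}. The trapping of an interface in a narrow passage goes back to \cite{Ma}, \cite{KS}. The effective potential of a thin domain is familiar from spectral theory \cite{FS}, and the passage to the ball rests on the link between exponential decay and the distance function found in \cite{Va}.

\section*{2. Barriers}
\setcounter{section}{2}\setcounter{equation}{0}

In this section we work with the equation $-\Delta v+Vv=f(v)$ in $\R^n$, $n\geq2$.

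\hd{Definition 2.1.}{\sl A barrier system $\Sy=(K,V,f,\lo,\up)$ in $\R^n$ consists of a bounded open convex set $K$, a convex function $V:\R^n\to\R$, a function $f\in C(\R)$ with $f(0)=0$, and two functions $\lo,\up$ which are smooth near $\overline K$. With $\RR[v]:=-\Delta v+Vv-f(v)$, we require that
\begin{gather}
\RR[\lo]<0<\RR[\up]\quad\mbox{on }\overline K,\label{B1}\\
\lo<\up\ \mbox{ and }\ 0<\up\quad\mbox{on }\overline K,\qquad \lo<0\quad\mbox{on }\partial K.\label{B2}
\end{gather}
Let $p\in K$ and let $\Sigma\subset\R^n$ be closed. We say that $\Sy$ separates the pair $(p,\Sigma)$ if
\begin{equation}\label{sep}
\lo(p)>0\qquad\mbox{and}\qquad \lo(p)>\up\quad\mbox{on }\Sigma\cap\overline K.
\end{equation}
A symmetry of $\Sy$ is a map $g\in O(n)$ with $gK=K$ and $V\circ g=V$.}
\medskip

A symmetry is not required to preserve $\lo$ or $\up$.

\hd{Remark 2.2.} {\bf (a)} The inequalities \eqref{B1}--\eqref{sep} are strict and hold on compact sets. They persist under small locally uniform changes of $V$ and $f$, under the addition of small constants to $\lo$ and $\up$, and when $K$ is replaced by a convex set close to it in the Hausdorff distance. Hence we may assume that $V$ is smooth, that $f$ is a polynomial, and that $K$ is smooth and uniformly convex. No symmetry is lost, if we mollify $V$ with a radial kernel and regularize $K$ as in \cite[Section 3.4]{Sch}, adding a small ball.

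{\bf (b)} For $\eta>0$ let $m_\eta$ be a smooth convex function with $m_\eta(s)=\max\{s,0\}$ for $|s|\geq\eta$. Put $M_\eta(v,w):=w+m_\eta(v-w)$. Then
$$
\max\{v,w\}\leq M_\eta(v,w)\leq\max\{v,w\}+\eta ,
$$
with equality on the left where $|v-w|\geq\eta$. Moreover,
$$
\Delta M_\eta(v,w)\geq t\,\Delta v+(1-t)\Delta w,\qquad t=m_\eta'(v-w)\in[0,1].
$$
Suppose that $\RR[v]\leq-\sigma<0$ where $v\geq w-\eta$, and that $\RR[w]\leq-\sigma$ where $w\geq v-\eta$. If $v,w$ are bounded and $\eta$ is small in terms of $\sigma$, it follows that $\RR[M_\eta(v,w)]<0$.

\hd{Lemma 2.3.}{\sl Let $K$ be bounded, open and convex, and let $Z\subset K$ be compact. Then there is a barrier system on $K$ with $V=0$ and $\lo>0$ on $Z$.}

\pf By Sard's theorem there is a smooth function $\psi$ which is positive on $Z$, negative on $\partial K$, and has $0$ as a regular value. Put $\lo=e^{\lambda\psi}-1$. On $\{\psi=0\}$ we have $\Delta\lo=\lambda^2|\nabla\psi|^2+\lambda\Delta\psi$. So, for a large $\lambda$ and some small $\eta>0$, we have $\Delta\lo>0$ on $\overline K\cap\{|\lo|\leq\eta\}$.

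Let $T=\max_{\overline K}|\lo|$. Choose a continuous $f$ with $f(0)=0$, $f\geq0$ on $[-T,T]$, $f(t)>\max_{\overline K}|\Delta\lo|$ for $\eta\leq|t|\leq T$, and $f(T+1)<0$. Finally take $\up\equiv T+1$.
\fin

The next lemma places a given system inside a larger set and adds an interface at a much lower height. By {\sl mean curvature} we mean the sum of the principal curvatures, taken to be positive for balls.

\hd{Lemma 2.4.}{\sl Let $\Sy_0=(K_0,V_0,f_0,\lo_0,\up_0)$ be a barrier system and put $O=\{y\in K_0:\ \lo_0(y)>0\}$. Let $K\supset K_0$ be bounded, open and convex, and let $\mu>0$. Let $E_-,E_+$ be open sets which are smoothly bounded in a neighbourhood of $\overline K$, and let $H_\pm$ be the mean curvature of $\partial E_\pm$. Assume that
\begin{gather}
\overline{E_-}\subset K\cap E_+,\qquad\overline{K_0}\subset E_+,\label{E1}\\
H_+>\mu\quad\mbox{on }\partial E_+\cap\overline K,\qquad H_-<\mu\quad\mbox{on }\partial E_-\setminus O.\label{E2}
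\end{gather}
Let finitely many pairs $(p,\Sigma)$ be given, each of one of the following types:

{\bf (i)} $(p,\Sigma)$ is separated by $\Sy_0$;

{\bf (ii)} $p\in E_-\cup O$, and $\Sigma$ is a closed set which does not meet $\overline K\cap\overline{E_+}$.

\noindent Then there is a barrier system on $K$ which separates all these pairs and whose potential is $V=V_0+\Lambda\dist(\cdot,K_0)$ for some $\Lambda>0$.}

\pf We choose the constants $c,\Lambda,\delta,a,\eta$ in this order. Let $\RR_0$ be the operator belonging to $\Sy_0$, and fix $c>0$ such that $\RR_0[\lo_0]\leq-2c$ on $\overline{K_0}$.

\smallskip
{\bf 1.} {\sl Confinement of $\up_0$.} Let $\chi$ be a smooth cut-off function with $0\leq\chi\leq1$ and $\chi=1$ near $\overline{K_0}$. We take its support so close to $\overline{K_0}$ that it lies in $E_+$, that $\up_0$ is smooth and positive near it, and that $\up_0<\lo_0(p)$ on $\Sigma\cap\supp\chi$ for the pairs of type {\bf (i)}. Put $\beta=\chi^3\up_0$.

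The continuous function $\RR_0[\beta]+c$ is positive on $\overline{K_0}$. It equals $c$ wherever $\beta=0$, since there $\chi=0$ and hence $\Delta\beta=0$. So $\beta\dist(\cdot,K_0)$ is positive on the compact set $\overline K\cap\{\RR_0[\beta]+c\leq0\}$. We can therefore fix $\Lambda$ so large that
\begin{equation}\label{beta}
-\Delta\beta+V\beta-f_0(\beta)+c>0\quad\mbox{on }\overline K.
\end{equation}

{\bf 2.} {\sl The interface.} Let $d_\pm$ be smooth near $\overline K$, positive in $E_\pm$, negative outside $\overline{E_\pm}$, and equal to the signed distance near $\partial E_\pm$. Then $-\Delta d_\pm=H_\pm$ on $\partial E_\pm$. Let $C\subset O$ be a compact neighbourhood of the set $\{y\in\partial E_-:\ H_-\geq\mu\}$, and put $K_+=\overline K$ and $K_-=\overline K\setminus C$. By \eqref{E2} there is $\sigma>0$ such that
\begin{equation}\label{curv}
|\nabla d_\pm|=1\quad\mbox{and}\quad\pm(-\Delta d_\pm-\mu)\geq\sigma\qquad\mbox{on }K_\pm\cap\{|d_\pm|\leq\sigma\}.
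\end{equation}

Let $q(s)=1/(1+e^{-s})$, so that $q'=q(1-q)$ and $q''=q(1-q)(1-2q)$. For small $\delta>0$ put
$$
\Gamma(w)=\delta^{-2}w(1-w)(2w-1)+\delta^{-1}\mu\,w(1-w),\qquad -1\leq w\leq2,
$$
and extend $\Gamma$ to a bounded continuous function on $\R$. Define
$$
w_\pm=q(d_\pm/\delta)\pm\delta^{3/2}.
$$
The derivative of $w(1-w)(2w-1)$ is $6w(1-w)-1$. Hence, with $q'$ and $q''$ evaluated at $d_\pm/\delta$,
\begin{align*}
\pm\big(-\Delta w_\pm-\Gamma(w_\pm)\big)={}&\pm\delta^{-2}q''\,(1-|\nabla d_\pm|^2)\pm\delta^{-1}q'\,(-\Delta d_\pm-\mu)\\
&+\delta^{-1/2}(1-6q')+O(\delta^{1/2}).
\end{align*}
On $K_\pm\cap\{|d_\pm|\leq\sigma\}$ the right-hand side is at least
$$
\delta^{-1/2}+q'\,(\sigma\delta^{-1}-6\delta^{-1/2})+O(\delta^{1/2}),
$$
by \eqref{curv}. Where $|d_\pm|\geq\sigma$, the factors $q'$ and $q''$ are exponentially small. In both cases the right-hand side exceeds $\frac12\delta^{-1/2}$ for small $\delta$. As $V$ is already fixed, we obtain
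\begin{equation}\label{w1}
\pm\big(-\Delta w_\pm+Vw_\pm-\Gamma(w_\pm)\big)\geq1\quad\mbox{on }K_\pm .
\end{equation}

Note that, for small $\delta$, we have $w_+>1$ on any given compact subset of $E_+$, and $w_-<0$ on any given compact set which is disjoint from $\overline{E_-}$. In view of \eqref{E1}, we may thus fix $\delta$ such that also
\begin{gather}
-1<w_-<1-\delta^{3/2},\qquad0<w_+<2,\qquad w_-<w_+\qquad\mbox{on }\overline K,\label{w2}\\
w_-<0\ \mbox{ on }\partial K,\qquad w_+>1\ \mbox{ on }\overline K\cap\supp\chi.\label{w3}
\end{gather}
For the pairs of type {\bf (ii)} we may assume in addition that $w_+<1/4$ on $\Sigma\cap\overline K$, and that $w_-(p)>3/4$ if $p\in E_-$.

\smallskip
{\bf 3.} {\sl The nonlinearity and the supersolution.} Let $\vartheta:\R\to[0,1]$ be continuous, with $\vartheta=0$ on $(-\infty,1-\delta^{3/2}]$ and $\vartheta=1$ on $[1,\infty)$. For small $a>0$ put
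$$
f(t)=a\,\Gamma(t/a)+\vartheta(t/a)\big(f_0(t)-c\big),\qquad\up=aw_++\beta .
$$
Then $f(0)=0$ and $\up>0$.

On $\overline K\cap\supp\chi$ we have $\up/a>1$ by \eqref{w3}. So $\RR[\up]$ converges there uniformly to the left-hand side of \eqref{beta} as $a\to0$. On the rest of $\overline K$ we have $\up=aw_+$, and $f_0(aw_+)<c$ for small $a$. There \eqref{w1} gives $\RR[\up]\geq a$. Thus $\RR[\up]>0$ on $\overline K$ for small $a$.

\smallskip
{\bf 4.} {\sl The subsolution.} By \eqref{w2} we have $\vartheta(w_-)=0$. Hence $\RR[aw_-]\leq-a$ on $\overline K\setminus C$, by \eqref{w1}.

Since $f_0(0)=0$, we have $f(t)\geq f_0(t)-c-o(1)$ as $a\to0$, uniformly for $t\geq-2a$. Also $V=V_0$ on $\overline{K_0}$. So, for small $a$,
$$
\RR[\lo_0]\leq-c/2\quad\mbox{on }\overline{K_0}\cap\{\lo_0\geq-2a\}.
$$
We take $a$ so small that moreover $\lo_0<-2a$ on $\partial K_0$ and $\lo_0>2a$ on $C$. For $0<\eta<a$ define
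$$
\lo=M_\eta(\lo_0,aw_-)\ \mbox{ in }K_0,\qquad\lo=aw_-\ \mbox{ elsewhere}.
$$
This function is smooth, because it equals $aw_-$ near $\partial K_0$. The set $\{\lo_0\geq aw_--\eta\}$ lies in $\{\lo_0\geq-2a\}$, and the set $\{aw_-\geq\lo_0-\eta\}$ does not meet $C$. By Remark 2.2(b), $\RR[\lo]<0$ on $\overline K$ for small $\eta$.

We have $aw_-<\up$ on $\overline K$ and $\lo_0<\beta<\up$ on $\overline{K_0}$. Hence $\lo<\up$ for small $\eta$. Since $\partial K$ does not meet $K_0$, we have $\lo=aw_-<0$ on $\partial K$. This proves \eqref{B1} and \eqref{B2}.

For a pair of type {\bf (i)} we have $\lo(p)\geq\lo_0(p)>0$ and $\up\leq\beta+2a$. So \eqref{sep} holds for small $a$, by the choice of $\chi$. For a pair of type {\bf (ii)} we have $\up=aw_+<a/4$ on $\Sigma\cap\overline K$, while $\lo(p)>3a/4$ for small $a$.
\fin

\section*{3. Passage to the ball}
\setcounter{section}{3}\setcounter{equation}{0}

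First we remove the potential, at the cost of one dimension. This is the step in which the convexity of $V$ is used.

\hd{Lemma 3.1.}{\sl Let $\Sy=(K,V,f,\lo,\up)$ be a barrier system in $\R^n$ which separates finitely many pairs $(p_j,\Sigma_j)$. Then there is a barrier system $\Sy'=(K',0,f^*,\lo',\up')$ in $\R^{n+1}$ with the following properties.

{\bf (i)} $\Sy'$ separates the pairs $\big((p_j,0),\Sigma_j\times\R\big)$.

{\bf (ii)} If $g$ is a symmetry of $\Sy$, then both maps $(y,z)\mapsto(gy,\pm z)$ are symmetries of $\Sy'$.

{\bf (iii)} $f^*$ is a polynomial, and $f^*\geq0$ on $[0,T]$ for some $T>\max_{\overline{K'}}\up'$.}

\pf By Remark 2.2(a) we may assume that $V$ is smooth and $f(t)=\sum_{i\geq1}c_it^i$ is a polynomial. Let $I=(-\pi/2,\pi/2)$ and put
$$
\hat f(t)=\sum_{i\geq1}\frac{c_i}{\gamma_i}\,t^i,\qquad\gamma_i=\frac2\pi\int_I\cos^{i+1}\zeta\,d\zeta .
$$
Then
\begin{equation}\label{avg}
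\int_I\hat f(t\cos\zeta)\cos\zeta\,d\zeta=\frac\pi2f(t),\qquad t\in\R .
\end{equation}
For small $\delta>0$ we define
$$
h=1-\frac{\delta^2}2V,\qquad K'=\Big\{(y,z):\ y\in K,\ |z|<\frac\pi2\,\delta\,h(y)\Big\},\qquad f^*(t)=\frac t{\delta^2}+\hat f(t).
$$
As $h$ is concave and positive on $\overline K$, the set $K'$ is convex, and {\bf (ii)} holds.

Let $v$ be either $\lo$ or $\up$. Let $\psi(y,\zeta)$ solve
\begin{equation}\label{corr}
-\psi_{\zeta\zeta}-\psi=\hat f(v\cos\zeta)-(-\Delta v+Vv)\cos\zeta+\frac\pi4\RR[v],
\end{equation}
with $\psi=\psi_\zeta=0$ at $\zeta=-\pi/2$. By \eqref{avg}, the right-hand side of \eqref{corr} is orthogonal to $\cos\zeta$ on $I$. Hence $\psi$ vanishes also at $\zeta=\pi/2$. The function $\psi$ is smooth and independent of $\delta$, so $|\psi|\leq C\cos\zeta$ on $\overline K\times\overline I$. Put
$$
U_v(y,z)=v(y)\cos\zeta+\delta^2\psi(y,\zeta),\qquad\zeta=\frac z{\delta h(y)} .
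$$

On $\overline{K'}$ the first and second $y$-derivatives of $\zeta$ are $O(\delta^2)$. Also $(\delta h)^{-2}=\delta^{-2}+V+O(\delta^2)$. Therefore
$$
-\Delta U_v-\delta^{-2}U_v=(-\Delta v+Vv)\cos\zeta-\psi_{\zeta\zeta}-\psi+O(\delta^2),
$$
and \eqref{corr} gives
$$
-\Delta U_v-f^*(U_v)=\frac\pi4\RR[v]+O(\delta^2)\quad\mbox{on }\overline{K'}.
$$
Moreover, $U_v=(v+O(\delta^2))\cos\zeta$.

Thus, for small $\delta$, the functions $U_{\lo}$ and $U_{\up}$ satisfy \eqref{B1}. They also satisfy $U_{\lo}\leq U_{\up}$ and $0\leq U_{\up}$ on $\overline{K'}$, and $U_{\lo}\leq0$ on $\partial K'$. For small $\delta$ the inequalities required in {\bf (i)} hold as well, and $f^*\geq0$ on $[0,T]$ with $T=\max_{\overline K}\up+1$. Having fixed $\delta$, we take $\lo'=U_{\lo}-\eta$ and $\up'=U_{\up}+\eta$ with a sufficiently small $\eta>0$.
\fin

Between strict barriers one finds a strictly stable solution, after a small change of the nonlinearity.

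\hd{Lemma 3.2.}{\sl Let $\Omega$ be a smooth bounded domain, $f\in C^\infty(\R)$ and $\sigma>0$. Let $\lo,\up\in C^{1,1}(\overline\Omega)$ satisfy $\lo<\up$ on $\overline\Omega$, $\lo<0<\up$ on $\partial\Omega$, and
$$
-\Delta\lo\leq f(\lo)-\sigma,\qquad-\Delta\up\geq f(\up)+\sigma\qquad\mbox{a.e.\ in }\Omega.
$$
Then for almost every $c\in(0,\sigma)$ there is a solution $u\in C^\infty(\overline\Omega)$ of $-\Delta u=f(u)+c$ in $\Omega$, $u=0$ on $\partial\Omega$, such that $\lo<u<\up$ and the first Dirichlet eigenvalue $\lambda_1$ of $-\Delta-f'(u)$ is positive.}

\pf Let $e(c)$ be the minimum of $J_c(v):=J(v)-c\int_\Omega v\,dx$ over the set $\{v\in H^1_0(\Omega):\ \lo\leq v\leq\up\}$, and let $u$ be a minimizer. By the variational form of the method of sub- and supersolutions \cite[Chapter I, Theorem 2.4 and its proof]{St}, $u$ solves the equation. It is smooth by elliptic regularity. The strong maximum principle gives $\lo<u<\up$ on $\overline\Omega$. So small smooth variations of $u$ are admissible, and $\lambda_1\geq0$.

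The function $e$ is an infimum of affine functions, hence concave. For almost every $c$ it therefore satisfies
$$
e(c+t)=e(c)+te'(c)+O(t^2)\qquad\mbox{as }t\to0.
$$
Fix such a $c$. From $e(c+t)\leq J_{c+t}(u)=e(c)-t\int_\Omega u\,dx$ we see that $e'(c)=-\int_\Omega u\,dx$.

Suppose that $\lambda_1=0$, and let $\varphi>0$ be a first eigenfunction. For small $s,t>0$,
$$
e(c+t)\leq J_{c+t}(u+s\varphi)=e(c)+te'(c)-ts\int_\Omega\varphi\,dx+O(s^3).
$$
Choosing $s=t^{2/3}$ we get $e(c+t)-e(c)-te'(c)\leq-t^{5/3}\int_\Omega\varphi\,dx+O(t^2)$, a contradiction.
\fin

We can now state the main result of the first part. Points of $\R^N$ are written as $x=(y,z)$, with $y\in\R^n$ and $z\in\R^{N-n}$.

\hd{Theorem 3.3.}{\sl Let $\Sy$ be a barrier system in $\R^n$ which separates finitely many pairs $(p_j,\Sigma_j)$, and let $N>n$. Then there is a smooth, uniformly convex, bounded domain $D\subset\R^N$ with the following properties.

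{\bf (i)} $D$ is invariant under the maps $(y,z)\mapsto(gy,\pm z_1,\ldots,\pm z_{N-n})$, for every symmetry $g$ of $\Sy$ and all choices of signs.

{\bf (ii)} For every $\eps\in(0,1]$ there are a polynomial $f_\eps$, positive on $\R$, and a strictly stable solution $u_\eps$ of {\bf (P)} with $\Omega=\Omega_\eps=B+\eps D$ and $f=f_\eps$, such that $(\eps p_j,0)\in\Omega_\eps$ and
\begin{equation}\label{concl}
u_\eps(\eps p_j,0)>u_\eps\quad\mbox{on }\big(\eps\Sigma_j\times\R^{N-n}\big)\cap\overline{\Omega_\eps}\qquad\mbox{for all }j.
\end{equation}}

\pf We apply Lemma 3.1 $N-n$ times and then regularize the convex set as in Remark 2.2(a). This yields a barrier system $(D,0,f,\lo,\up)$ in $\R^N$, where $D$ is smooth, uniformly convex and satisfies {\bf (i)}. The system separates the pairs $(P_j,\Sigma_j')$, where $P_j=(p_j,0)$ and $\Sigma'_j=\Sigma_j\times\R^{N-n}$. The function $f$ is a polynomial with $f(0)=0$ and $f\geq0$ on $[0,T]$, where $T>\max_{\overline D}\up$.

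Let $d=\dist(\cdot,D)$. Outside $\overline D$ this function is smooth, and $0\leq\Delta d\leq C_0$ there. Choose $\delta\in(0,1/3)$ and $\eta>0$ such that the following holds on $\{d\leq3\delta\}$: the inequalities \eqref{B1} are satisfied, $\lo<\up$, $\eta\leq\up\leq T$, $\lo\leq-\eta$ outside $D$, and $\up<\lo(P_j)$ on $\Sigma'_j$.

Without changing them on $\{d\leq2\delta\}$, we interpolate $\lo$ and $\up$ to the constants $-\eta$ and $\eta$ by means of a cut-off function. They become smooth functions on $\R^N$ with
$$
\lo<\up,\quad\eta\leq\up\leq T\quad\mbox{in }\R^N,\qquad\lo\leq-\eta\quad\mbox{outside }D.
$$
Let $C_1$ be a bound for $|\Delta\lo|$, $|\Delta\up|$ and $\max_{[0,T]}f$.

Put $R=1/\eps$ and $\Omega=D+RB=\{d<R\}$. For large $\kappa$ let $\alpha=\kappa-C_0$ and define
\begin{gather*}
f_\kappa(t)=f(t)\quad(t\geq0),\qquad f_\kappa(t)=\kappa^2|t|\quad(t\leq0),\\
\chi_1(s)=\frac\eta2\big(\cosh(\alpha s)-1\big),\qquad\chi_2(s)=\eta\big(\cosh(\kappa\max\{s-\delta,0\})-1\big),\\
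\underline U=\lo-\chi_1(d),\qquad\overline U=\up-\chi_2(d).
\end{gather*}
Both $\underline U$ and $\overline U$ belong to $C^{1,1}(\overline\Omega)$. We claim that for large $\kappa$ they are strict barriers for $f_\kappa$.

\smallskip
{\bf 1.} Since $f(0)=0$, we have $f_\kappa\geq f$ on the range of $\lo$ for large $\kappa$. Hence $\underline U=\lo$ is a strict subsolution in $D$. Outside $\overline D$ we have $\underline U\leq-\eta-\chi_1(d)$, and therefore
\begin{align*}
-\Delta\underline U-f_\kappa(\underline U)&\leq C_1+\frac\eta2(\alpha^2+C_0\alpha)\cosh(\alpha d)-\frac\eta2\kappa^2\big(\cosh(\alpha d)+1\big)\\
&\leq C_1-\frac\eta2\kappa^2 .
\end{align*}

{\bf 2.} On $\{d\leq\delta\}$ the function $\overline U=\up>0$ is a strict supersolution. On $\{d>\delta\}$ we have $-\Delta\overline U\geq-C_1+\kappa^2(\chi_2(d)+\eta)$, because $\Delta d\geq0$. We also have $f_\kappa(\overline U)\leq C_1+\kappa^2\chi_2(d)$. Hence
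$$
-\Delta\overline U-f_\kappa(\overline U)\geq\eta\kappa^2-2C_1 .
$$

{\bf 3.} For $\delta\leq s\leq R$ we have $\alpha s-\kappa(s-\delta)\geq\kappa\delta-C_0R$, which tends to infinity with $\kappa$. So $\chi_1\geq\chi_2$ on $[0,R]$ for large $\kappa$. It follows that $\underline U<\overline U$ on $\overline\Omega$. With $M=\chi_2(R)$, it also follows that $\underline U<-M<\overline U$ on $\partial\Omega$.

\smallskip
{\bf 4.} On $\Sigma_j'\cap\{d\leq2\delta\}$ we have $\overline U\leq\up<\lo(P_j)=\underline U(P_j)$. On $\{d\geq2\delta\}$ we have $\overline U\leq T-\chi_2(2\delta)<0<\underline U(P_j)$ for large $\kappa$.

\smallskip
Now fix $\kappa$. The functions $\underline U+M$ and $\overline U+M$ are barriers for the nonlinearity $t\mapsto f_\kappa(t-M)$, with a positive margin. This nonlinearity is continuous and non-negative on a compact interval that contains their ranges. So it can be approximated there, within the margin, by the square $Q^2$ of a polynomial.

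Lemma 3.2 gives $c>0$ and a solution of $-\Delta u=Q(u)^2+c$ in $\Omega$, $u=0$ on $\partial\Omega$, with $\lambda_1>0$ and $\underline U+M<u<\overline U+M$. It is positive by the maximum principle, and step 4 shows that $u(P_j)>u$ on $\Sigma'_j\cap\overline\Omega$. Since $\eps\Omega=\Omega_\eps$, the functions $u_\eps(x)=u(x/\eps)$ and $f_\eps=\eps^{-2}(Q^2+c)$ have the required properties.
\fin

\section*{4. Solutions with many maxima}
\setcounter{section}{4}\setcounter{equation}{0}

\hd{Theorem 4.1.}{\sl Let $N\geq3$ and $k\geq2$. There is a smooth, uniformly convex, bounded domain $D\subset\R^N$, symmetric about the hyperplanes $\{x_2=0\},\ldots,\{x_N=0\}$, with the following property. For every $\eps\in(0,1]$ there is a polynomial $f>0$ such that problem {\bf (P)} in $\Omega_\eps=B+\eps D$ has a strictly stable solution with at least $k$ local maximum points. This solution has a disconnected superlevel set.}

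\pf We show by induction that for every $k\geq1$ there is a barrier system in $\R^2$ with the symmetry $y_2\mapsto-y_2$ and the following property. There are points $p_1,\ldots,p_k$ at which $\lo>0$, and numbers $s_1,\ldots,s_{k-1}$, such that for $1\leq j<k$
\begin{equation}\label{ind}
\begin{gathered}
p_j\cdot e_1<s_j<p_{j+1}\cdot e_1,\\
(p_j,\{y_1=s_j\})\ \mbox{ and }\ (p_{j+1},\{y_1=s_j\})\ \mbox{ are separated.}
\end{gathered}
\end{equation}
For $k=1$ we apply Lemma 2.3 to a disc centred at the origin, with $Z=\{0\}$ and $p_1=0$.

Let $\Sy_0$ be such a system for some $k$. A dilation of the variable $y$ multiplies $V_0$ and $f_0$ by a positive constant and changes nothing else. So we may assume that $\overline{K_0}\subset B_1(0)$. We take $\mu=1/4$ and
\begin{gather*}
K=\big\{-2<y_1<110,\ |y_2|<2+y_1/20\big\},\\
E_-=B_5\big((100,0)\big),\qquad E_+=B_1(0)\cup B_3\big((10,0)\big)\cup\{y_1>10\}.
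\end{gather*}
The point $(100,0)$ has distance greater than $6$ from $\partial K$, so \eqref{E1} holds. On $\overline K\cap\{y_1\leq10\}$ we have $|y_2|\leq5/2<3$. Hence, near $\overline K$, the boundary of $E_+$ consists of the unit circle and of an arc of a circle of radius $3$. Thus $H_+\geq1/3>\mu$ there, while $H_-=1/5<\mu$. This is \eqref{E2}.

Put $p_{k+1}=(100,0)$ and $s_k=4$. The line $\{y_1=4\}$ does not meet $\overline{E_+}$. So the two new pairs in \eqref{ind} are of type {\bf (ii)} in Lemma 2.4, and the old ones are of type {\bf (i)}. The lemma yields the system for $k+1$. It retains the symmetry $y_2\mapsto-y_2$, since $K$, $K_0$ and $V_0$ have it.

Now apply Theorem 3.3 with $n=2$. The hyperplanes $\{x_1=\eps s_j\}$ cut $\overline{\Omega_\eps}$ into $k$ compact pieces. By \eqref{concl}, the value $u_\eps(\eps p_j,0)$ exceeds all values of $u_\eps$ on the boundary of the $j$-th piece. So each piece has a local maximum point in its interior.

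Finally, let $t$ be the maximum of $u_\eps$ on $\{x_1=\eps s_1\}$. Then $\{u_\eps>t\}$ has points on both sides of this hyperplane and does not meet it.
\fin

\hd{Remark 4.2.} The dimension in Theorem 4.1 is optimal by Theorem B. The number $N-1$ of symmetry hyperplanes is optimal by Theorem A.

\section*{5. Symmetry breaking}
\setcounter{section}{5}\setcounter{equation}{0}

In $\R^3$ we use cylindrical coordinates $y=(\xi,r\cos\theta,r\sin\theta)$. Let $\rho(\xi,\theta)$ be smooth and let $\tau>0$ be small. The boundary of $\{r<1+\tau\rho\}$ has mean curvature
\begin{equation}\label{lin}
1-\tau\MM\rho+O(\tau^2),\qquad\mbox{where }\MM\rho:=\rho+\rho_{\theta\theta}+\rho_{\xi\xi},
\end{equation}
uniformly for bounded $\xi$. We fix the numbers
$$
L=10000,\qquad L_0=9950,\qquad\xi_0=9850,
$$
and the function
$$
b(\xi,\theta)=-1+\frac\xi L\cos3\theta,
$$
which will describe the inner tube. Note that $-2\leq b\leq-1/200$ for $|\xi|\leq L_0$. We first construct the barriers for the linearized problem. The cosine profiles below are the linearizations of Delaunay's unduloids.

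\hd{Lemma 5.1.}{\sl There are smooth functions $\rho_+(\xi)$, $\xi\in\R$, and $\rho_-(\xi,\theta)$, $|\xi-\xi_0|\leq50$, $\theta\in\R/2\pi\mathbb Z$, with the following properties.

{\bf (a)} $\MM\rho_+<0$ wherever $\rho_+\leq0.6$. Moreover, $\rho_+>b$ for $|\xi|\leq L_0$, $\rho_+<0$ for $\xi\leq0$, and $\rho_+>0.6$ for $\xi\geq\pi$.

{\bf (b)} $\MM\rho_->0$ wherever $\rho_-\geq b$. Moreover, $\rho_-\leq0.3$ everywhere, $\rho_->1/4$ for $\xi=\xi_0$, and $\rho_-<-3$ for $|\xi-\xi_0|=50$.}

\pf {\bf (a)} Let $\omega(\xi)=-\frac18-\frac34\cos\xi$. Then $\MM\omega=-1/8$, $\omega(0)=-7/8$ and $\omega(\pm\pi)=5/8$. For small $\eta$ put
$$
\rho_+=\left\{\begin{array}{ll}
-1/400&\mbox{if }\xi\leq-\pi,\\
-M_\eta(1/400,-\omega)&\mbox{if }-\pi\leq\xi\leq0,\\
\omega&\mbox{if }0\leq\xi\leq\pi.
\end{array}\right.
$$
We extend this function smoothly to $\xi>\pi$ with values greater than $0.6$. The middle expression is a smoothed minimum of $-1/400$ and $\omega$. It equals $-1/400$ near $\xi=-\pi$ and $\omega$ near $\xi=0$. The inequalities in Remark 2.2(b) give $\MM\rho_+\leq-1/400$ for $\xi\leq\pi$.

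For $|\xi|\leq\pi$ we have $b<-0.99<-7/8-\eta\leq\rho_+$. For $\pi\leq|\xi|\leq L_0$ we have $b\leq-1/200<\rho_+$. The remaining assertions are clear.

\smallskip
{\bf (b)} Extend $\cos(\theta-\pi/3)$ from $[0,2\pi/3]$ periodically and round off the corners, which lie at the points where $\cos3\theta=1$. We obtain a smooth function $m(\theta)$ with $1/2\leq m\leq1$ and
$$
m''+m=0\quad\mbox{wherever }\cos3\theta\leq0.99 .
$$
Put
$$
\rho_1=\frac1{100}-\Big(\frac1{10}+\frac{(\xi-\xi_0)^2}{400}\Big)m(\theta),\qquad\rho_2=\frac1{100}+\frac14\cos(\xi-\xi_0).
$$
Then $\MM\rho_2=1/100$, and
\begin{equation}\label{r1}
\MM\rho_1=\frac1{100}-\frac m{200}\geq\frac1{200}\quad\mbox{where }\cos3\theta\leq0.99 .
\end{equation}
We always have $\rho_1\leq-0.04$. Since $\xi/L\geq0.98$, we have $b>-0.03$ where $\cos3\theta\geq0.99$. Hence
\begin{equation}\label{r2}
\rho_1<b-0.01\quad\mbox{where }\cos3\theta\geq0.99 .
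\end{equation}

For $|\xi-\xi_0|=\pi$ we have $\rho_2=-0.24$ and $\rho_1>-0.12$. So, with $\eta=1/1000$, a smooth function is defined by
$$
\rho_-=M_\eta(\rho_1,\rho_2)\ \mbox{ if }|\xi-\xi_0|\leq\pi,\qquad\rho_-=\rho_1\ \mbox{ otherwise}.
$$
Consider a point where $\rho_-\geq b$. If $|\xi-\xi_0|<\pi$ and $\rho_2>\rho_1+\eta$, then $\rho_-=\rho_2$ nearby, and $\MM\rho_->0$. Otherwise $\rho_-\leq\rho_1+2\eta$, so that $\cos3\theta<0.99$ by \eqref{r2}. Then \eqref{r1} and Remark 2.2(b) give $\MM\rho_-\geq1/200$.

Finally, $\rho_-\leq0.26+\eta$ everywhere and $\rho_-\geq0.26$ for $\xi=\xi_0$. For $|\xi-\xi_0|=50$ we have $\rho_-\leq0.01-6.35/2<-3$.
\fin

\hd{Theorem 5.2.}{\sl Let $N\geq4$. There is a smooth, uniformly convex, bounded domain $D\subset\R^N$ which is invariant under all the maps
\begin{equation}\label{inv}
g=\operatorname{diag}(-1,-1,\pm1,\ldots,\pm1)
\end{equation}
and has the following property. For every $\eps\in(0,1]$ there is a polynomial $f>0$ such that problem {\bf (P)} in $\Omega_\eps=B+\eps D$ has a strictly stable solution $u$ with $u\circ g\not\equiv u$ for every $g$ in \eqref{inv}. In particular, $\Omega_\eps=-\Omega_\eps$, but $u$ is not even.}

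\pf We apply Lemma 2.4 in $\R^3$ with $\mu=1$. For small $\tau>0$ let
\begin{align*}
K&=\big\{|\xi|<L,\ r<1+\tau/2\big\},\\
K_0&=\big\{|\xi|<L_0,\ y_2\cos\phi+y_3\sin\phi<1+\tau b(\xi,\phi)\ \mbox{ for all }\phi\big\}.
\end{align*}
Both sets are open and convex, because $b$ is affine in $\xi$. We have $b(\xi,-\phi)=b(\xi,\phi)$ and $b(-\xi,\phi+\pi)=b(\xi,\phi)$. So both sets are invariant under $y_3\mapsto-y_3$ and under $y\mapsto-y$. We claim that
\begin{equation}\label{core}
\big\{|\xi|<L_0,\ r<1+\tau b-23\tau^2\big\}\subset K_0\subset\big\{|\xi|<L_0,\ r<1+\tau b\big\}.
\end{equation}

The second inclusion follows by taking $\phi=\theta$. It shows that $K_0\subset K$. For the first one we may assume that $r\geq1/2$. Writing $\phi=\theta+s$ with $|s|\leq\pi$, we have
$$
r\cos s\leq r-\frac{s^2}{\pi^2},\qquad\tau b(\xi,\phi)\geq\tau b(\xi,\theta)-3\tau|s|,\qquad3\tau|s|\leq\frac{s^2}{\pi^2}+23\tau^2 .
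$$
These three inequalities give the first inclusion.

\smallskip
{\bf 1.} Let $E_+=\{r<1+\tau\rho_+(\xi)\}$. By Lemma 5.1(a) and \eqref{core} we have $\overline{K_0}\subset E_+$. On $\partial E_+\cap\overline K$ we have $\rho_+\leq1/2$. So $H_+>1$ there for small $\tau$, by \eqref{lin} and Lemma 5.1(a).

\smallskip
{\bf 2.} Consider the set $\{|\xi-\xi_0|<50,\ r<1+\tau\rho_-\}$. Its closure lies in $K\cap E_+$, because $\rho_-\leq0.3$. Its two closed end faces lie in $K_0$ for small $\tau$, by \eqref{core}, because there $\rho_-<-3\leq b-1$. We round off the two edges inside $K_0$ and call the resulting smooth domain $E_-$. Then \eqref{E1} holds.

By Lemma 5.1(b) and compactness there is $\sigma>0$, independent of $\tau$, such that $\MM\rho_-\geq\sigma$ wherever $\rho_-\geq b-\sigma$. For small $\tau$, the corresponding part of the surface $r=1+\tau\rho_-$ has mean curvature less than $1$, by \eqref{lin}. The rest of $\partial E_-$ lies in $K_0$, by \eqref{core}. Hence
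$$
Z=\{y\in\partial E_-:\ H_-(y)\geq1\}
$$
is a compact subset of $K_0$. We fix such a $\tau$. Lemma 2.3 provides a barrier system $\Sy_0$ on $K_0$ with $V_0=0$ and $\lo_0>0$ on $Z$. For this system \eqref{E2} holds.

\smallskip
{\bf 3.} Let $p=(\xi_0,1+\tau/8,0)$. Then $p\in E_-$, since $\rho_->1/4$ for $\xi=\xi_0$. On the other hand $-p\notin\overline{E_+}$, since $\rho_+(-\xi_0)<0$. So $(p,\{-p\})$ is a pair of type {\bf (ii)}. Lemma 2.4 gives a barrier system on $K$ which separates it. Its potential is $\Lambda\dist(\cdot,K_0)$. Hence it has the symmetries $\operatorname{diag}(-1,-1,\pm1)$.

\smallskip
Now apply Theorem 3.3 with $n=3$. The domain $D$ is invariant under the maps \eqref{inv}. Each of them sends the point $x=(\eps p,0)$ to $-x$, because only the first two coordinates of $x$ are non-zero. By \eqref{concl} we have $u_\eps(x)>u_\eps(-x)$.
\fin

Combined with Theorem A, this gives a converse to the theorem of Gidas, Ni and Nirenberg.

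\hd{Corollary 5.3.}{\sl Let $N\geq4$, and let $g\in O(N)$ satisfy $g^2=I$ and $g\neq I$. The following statements are equivalent.

{\bf (i)} $g$ is the reflection in a hyperplane.

{\bf (ii)} For every smooth, bounded, convex, $g$-invariant domain and every locally Lipschitz $f$, all solutions of {\bf (P)} are $g$-invariant.

{\bf (iii)} There is a $C^\infty$-neighbourhood of the unit ball such that, for every uniformly convex, $g$-invariant domain in it and every positive polynomial $f$, all strictly stable solutions of {\bf (P)} are $g$-invariant.}

\pf Theorem A shows that {\bf (i)} implies {\bf (ii)}, and {\bf (ii)} implies {\bf (iii)}. If $g$ is not a reflection, then its eigenvalue $-1$ has multiplicity at least two. So $g$ has the form \eqref{inv} in suitable orthonormal coordinates. The support function of $\Omega_\eps$ is $1+\eps h_D$, where $h_D$ is the smooth support function of $D$. Hence Theorem 5.2 with small $\eps$ contradicts {\bf (iii)}.
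\fin

\hd{Remark 5.4.} Our nonlinearities depend on $\eps$, and the features we construct are small compared with $\max u$. So there is no conflict with the approximate symmetry proved in \cite{Ro}. The construction does not settle the following cases:

{\bf 1.} question {\bf (Q1)} for unstable solutions in the plane;

{\bf 2.} question {\bf (Q2)} for $N=2,3$, and for general symmetries of order at least three;

{\bf 3.} question {\bf (Q1)} for $N\geq3$ within restricted classes, such as convex $f$ or global minimizers of $J$.

\begin{thebibliography}{99}\small

\bibitem{BN} H. Berestycki, L. Nirenberg, On the method of moving planes and the sliding method. {\sl Bol. Soc. Brasil. Mat.} {\bf 22} (1991), 1--37.

\bibitem{BL} H. J. Brascamp, E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. {\sl J. Funct. Anal.} {\bf 22} (1976), 366--389.

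\bibitem{Br} F. Brock, Continuous rearrangement and symmetry of solutions of elliptic problems. {\sl Proc. Indian Acad. Sci. Math. Sci.} {\bf 110} (2000), 157--204.

\bibitem{BT} F. Brock, P. Tak\'a\v{c}, Symmetry and stability of non-negative solutions to degenerate elliptic equations in a ball. arXiv:1912.09324.

\bibitem{CC} X. Cabr\'e, S. Chanillo, Stable solutions of semilinear elliptic problems in convex domains. {\sl Selecta Math.} {\bf 4} (1998), 1--10.

\bibitem{CLPZZ} H.-G. Chen, P. Luo, S. Peng, F. Zhong, Y. Zhou, Uniqueness of positive solutions of the Lane--Emden equation in smooth convex planar domains. arXiv:2611.39692.

\bibitem{Ch} X. Chen, Generation and propagation of interfaces for reaction-diffusion equations. {\sl J. Differential Equations} {\bf 96} (1992), 116--141.

\bibitem{DP} L. Damascelli, F. Pacella, Monotonicity and symmetry of solutions of $p$-Laplace equations, $1<p<2$, via the moving plane method. {\sl Ann. Scuola Norm. Sup. Pisa} {\bf 26} (1998), 689--707.

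\bibitem{Da} E. N. Dancer, The effect of domain shape on the number of positive solutions of certain nonlinear equations. {\sl J. Differential Equations} {\bf 74} (1988), 120--156.

\bibitem{DG} F. De Regibus, M. Grossi, On the number of critical points of stable solutions in bounded strip-like domains. {\sl J. Differential Equations} {\bf 306} (2022).

\bibitem{DGM} F. De Regibus, M. Grossi, D. Mukherjee, Uniqueness of the critical point for semi-stable solutions in $\R^2$. {\sl Calc. Var. Partial Differential Equations} {\bf 60} (2021).

\bibitem{ESS} L. C. Evans, H. M. Soner, P. E. Souganidis, Phase transitions and generalized motion by mean curvature. {\sl Comm. Pure Appl. Math.} {\bf 45} (1992), 1097--1123.

\bibitem{FS} L. Friedlander, M. Solomyak, On the spectrum of the Dirichlet Laplacian in a narrow strip. {\sl Israel J. Math.} {\bf 170} (2009), 337--354.

\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, Symmetry and related properties via the maximum principle. {\sl Comm. Math. Phys.} {\bf 68} (1979), 209--243.

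\bibitem{GG} F. Gladiali, M. Grossi, On the number of critical points of solutions of semilinear equations in $\R^2$. {\sl Amer. J. Math.} {\bf 144} (2022).

\bibitem{Gr} M. Grossi, On the number of critical points of solutions of semilinear elliptic equations. {\sl Electron. Res. Arch.} {\bf 29} (2021).

\bibitem{HNS} F. Hamel, N. Nadirashvili, Y. Sire, Convexity of level sets for elliptic problems in convex domains or convex rings: two counterexamples. {\sl Amer. J. Math.} {\bf 138} (2016), 499--527.

\bibitem{KS} R. V. Kohn, P. Sternberg, Local minimisers and singular perturbations. {\sl Proc. Roy. Soc. Edinburgh Sect. A} {\bf 111} (1989), 69--84.

\bibitem{Li} P.-L. Lions, Two geometrical properties of solutions of semilinear problems. {\sl Applicable Anal.} {\bf 12} (1981), 267--272.

\bibitem{ML} L. G. Makar-Limanov, Solution of Dirichlet's problem for the equation $\Delta u=-1$ in a convex region. {\sl Math. Notes} {\bf 9} (1971), 52--53.

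\bibitem{Ma} H. Matano, Asymptotic behavior and stability of solutions of semilinear diffusion equations. {\sl Publ. Res. Inst. Math. Sci.} {\bf 15} (1979), 401--454.

\bibitem{Ro} E. Rosset, An approximate Gidas--Ni--Nirenberg theorem. {\sl Math. Methods Appl. Sci.} {\bf 17} (1994), 1045--1052.

\bibitem{Sch} R. Schneider, {\sl Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed. Cambridge University Press, 2014.

\bibitem{St} M. Struwe, {\sl Variational Methods}, 4th ed. Springer, 2008.

\bibitem{Va} S. R. S. Varadhan, On the behavior of the fundamental solution of the heat equation with variable coefficients. {\sl Comm. Pure Appl. Math.} {\bf 20} (1967), 431--455.

\end{thebibliography}
\end{document}
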